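\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}

\title{\bf High Dimensional Expanders Have Super-Exponential Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The degree of an $n$-dimensional simplicial complex is the largest number of $n$-faces that contain a common vertex. Ramanujan complexes are bounded degree $\lambda$-high dimensional expanders, and their degree is roughly $\lambda^{-n^2}$. We prove that an exponent growing polynomially faster than $n$ is unavoidable: for $n\ge 200$ and $\lambda$ small enough, every infinite family of partite or two-sided $\lambda$-high dimensional expanders has degree at least $\lambda^{-n^{3/2}/40}$. No symmetry or regularity is assumed. We also show that super-exponential degree is forced as soon as the expansion is better than the trickling-down threshold by a constant factor. In that range the degree of an infinite family is $\exp(\Omega(n\log n))$ in general, $\exp(\Omega(n^{3/2}))$ if the complexes are type-regular, and $\exp(\Omega(n^2))$ if they are hyper-regular. At the threshold itself exponential degree is possible. This answers a question of Dikstein and Hopkins, who proved degree lower bounds for hyper-regular complexes and asked whether hyper-regularity can be dropped.
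\end{abstract}

\section{Introduction}
Let $X$ be a pure $n$-dimensional simplicial complex. Its \emph{degree} $\Delta(X)$ is the maximum, over the vertices $v$, of the number of $n$-faces containing $v$. We call $X$ a $\lambda$-high dimensional expander (HDX) if the 1-skeletons of $X$ and of its links have second eigenvalue at most $\lambda$. For every $n$ and $\lambda>0$ there are infinite families of such complexes of bounded degree. The subject of this paper is how large that bound has to be.

\begin{example}
In an $n$-dimensional Ramanujan complex \cite{LSV} the link of a vertex is the complex of flags in $\mathbb F_q^{n+1}$. For fixed $n$ and $q\to\infty$ this gives $\lambda=(1+o(1))q^{-1/2}$ and $\Delta=\lambda^{-n(n+1)+o(1)}$.
\end{example}

For graphs the price of expansion is given by the Alon--Boppana theorem. In dimension $n$, multiplying the sizes of the links along a flag of faces only suggests an exponent linear in $n$. Exponential degree is indeed enough for weaker objects, such as the set system of length $n$ walks on an expander. The gap matters in applications like agreement testing \cite{DK,DH}, where the dimension governs the error and the degree governs the overhead.

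The same issue appears in the work of Friedgut and Iluz \cite{FI}. They obtain hyper-regular expanders of every dimension by symmetrizing type-regular ones. The degrees they get are doubly exponential in $n$, and they look for ways to reduce this. We show that a super-exponential degree is a consequence of expansion alone, and that it is already present before any symmetrization.

\paragraph*{Previous work}
\begin{enumerate}
\item Lubotzky--Samuels--Vishne \cite{LSV} and Kaufman--Oppenheim \cite{KO}: bounded degree HDX for all $n$ and $\lambda$. Their degree is $\lambda^{-\Omega(n^2)}$.
\item Chapman--Linial--Peled \cite{CLP}: an Alon--Boppana bound for $(a,b)$-regular graphs, and a tradeoff between their local and global expansion.
\item Oppenheim \cite{Opp}: if all links are connected and the 1-dimensional ones have second eigenvalue at most $\gamma/n$ with $\gamma<1$, then every link expands. The value $\gamma=1$ is the \emph{trickling-down threshold}. Product constructions \cite{LMY,Gol} reach this threshold but do not pass it.
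\item Dikstein--Hopkins \cite{DH} is the closest work to ours. They observe that exponential degree is possible at the threshold. Beyond it, they prove that the $k$-skeleton of a \emph{hyper-regular} bounded degree complex has degree $2^{\Omega(k^2)}$ for $k$ up to about $\sqrt n$. They ask whether the assumption of hyper-regularity can be dropped.
\end{enumerate}

\paragraph*{Main results}
The complete complex is an excellent expander whose degree can be small, so some form of sparsity must be assumed. We only require that the \emph{density} of $X$, the largest weight of the neighborhood of a vertex, is small. This holds for all large members of a bounded degree family (Observation \ref{obs:dens}). Complexes may carry arbitrary weights unless we say otherwise.

\begin{theorem}\label{thm:small}
For every $n\ge 200$ there is $\lambda_0(n)>0$ such that the following holds for $0<\lambda\le\lambda_0(n)$. Let $X$ be an $n$-dimensional complex of density at most $\lambda$, which is either a two-sided $\lambda$-HDX or an $(n+1)$-partite one-sided $\lambda$-HDX. Then
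\[
\Delta(X)\ \ge\ \lambda^{-n^{3/2}/40}.
\]
\end{theorem}

The second theorem asks for much less expansion. It is stated for $\eta$-expanders, in which the links of all faces with at most $n/2$ vertices have second eigenvalue at most $\eta/n$. A complex with parameter $\gamma<1$ as in item 3 above is an $\eta$-expander for $\eta=\max\{2,\gamma/(1-\gamma)\}$.

\begin{theorem}\label{thm:threshold}
For every $\eta\ge2$ there are $c>0$ and $n_0$ such that the following holds for $n\ge n_0$. Let $X$ be an $n$-dimensional $\eta$-expander of density at most $1/2$.
\begin{enumerate}
\item $\Delta(X)\ge n^{cn}$, and some vertex has at least $e^{cn}$ neighbors.
\item If $X$ is type-regular, then $\Delta(X)\ge \exp(cn^{3/2})$.
\item If $X$ is hyper-regular, then $\Delta(X)\ge \exp(cn^{2})$.
\end{enumerate}
\end{theorem}

Part 1 answers the question of \cite{DH}. The bound on the number of neighbors gives degree $2^{\Omega(k^2)}$ for the $k$-skeleton for all $k\le\sqrt n$, and the bound on $\Delta$ rules out exponential degree beyond the threshold. Part 2 covers every subgroup geometry system, since these are type-regular \cite{FI}. It shows that such an expander with $N$ top faces and density at most $1/2$ has dimension $O((\log N)^{2/3})$. Part 3 carries the bound of \cite{DH} up to the top dimension. We do not close the gap between the exponents $n^{3/2}$ and $n^2$; see Section \ref{sec:further}.

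The exponent $3/2$ comes from a dichotomy. Fix a vertex $u$ of a typical top face. Since the density is small, $u$ is strongly dependent on the other vertices of the face. Expansion lets us reveal $\Omega(n)$ of them in an order $v_1,v_2,\ldots$ in which each one gives new information about $u$. Now condition also on $\sqrt n$ random vertices of the face. If most steps stay informative, then $u$ still has entropy $\Omega(n)$, and we can collect this amount from $\sqrt n$ different vertices. If they do not, then a typical $v_t$ depends on $\Omega(\sqrt n)$ disjoint blocks of vertices. By expansion again, $v_t$ then has entropy $\Omega(\sqrt n)$ given its predecessors, and we can collect this amount $\Omega(n)$ times.

\paragraph*{Organization}
The rest of this section gives the definitions and the short proof of the hyper-regular case. Section \ref{sec:tools} contains two inequalities about correlation, from which Theorem \ref{thm:small} is derived in Section \ref{sec:small}. In Section \ref{sec:threshold} we prove a Chernoff bound for $\eta$-expanders and use it for the remaining parts of Theorem \ref{thm:threshold}. Section \ref{sec:further} lists open questions. Logarithms are natural throughout.

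\subsection{Weighted complexes and expansion}
A \emph{weighted complex} is a finite pure $n$-dimensional simplicial complex with a probability measure of full support on its $n$-faces, which we call top faces. It is \emph{unweighted} if the measure is uniform. It is \emph{$(n+1)$-partite} if each vertex has a type in $I=\{0,\ldots,n\}$ and each top face has one vertex of each type.

\begin{definition}[Link]
Let $S$ be a face, possibly empty. Choose a random top face conditioned to contain $S$, and list its other vertices in a uniformly random order $y_1,y_2,\ldots$. These vertices form a random top face of the link $X_S$. We write $\mu_S$ for the law of $y_1$. A \emph{random $k$-block of $X_S$} is the tuple $(y_1,\ldots,y_k)$.
\end{definition}

For $|S|\le n-1$, let $\lambda(S)$ be the second largest eigenvalue of the reversible walk from $y_1$ to $y_2$. For $\lambda\ge0$, the bound $\lambda(S)\le\lambda$ says that every real function $f$ satisfies
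\begin{equation}\label{eq:mix}
\E\,[f(y_1)f(y_2)]\ \le\ (\E f(y_1))^2+\lambda\Var f(y_1).
\end{equation}

\begin{definition}[High dimensional expander]
$X$ is a \emph{one-sided $\lambda$-HDX} if $\lambda(S)\le\lambda$ for all faces with $|S|\le n-1$. It is a \emph{two-sided $\lambda$-HDX} if, in addition, all these walks have smallest eigenvalue at least $-\lambda$. For $\eta\ge2$, it is an \emph{$\eta$-expander} if $\lambda(S)\le\eta/n$ whenever $|S|\le n/2$.
\end{definition}

The last notion is a form of spectral independence \cite{ALO}. We use one external result.

\begin{lemma}[Trickling-Down Theorem \cite{Opp}]\label{lem:trickle}
Let $Y$ be a weighted $r$-dimensional complex such that $Y$ and all its links of dimension at least $1$ are connected. Suppose that all $1$-dimensional links have second eigenvalue at most $\lambda$, where $\lambda\ge0$ and $(r-1)\lambda<1$. Then $Y$ is a one-sided $\frac{\lambda}{1-(r-1)\lambda}$-HDX.
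\end{lemma}

\begin{definition}[Density]
The density of $X$ is $\max_v\mu_\emptyset(N(v))$, where $N(v)$ is the set of neighbors of $v$ in the 1-skeleton.
\end{definition}

\begin{observation}\label{obs:dens}
An unweighted complex of degree $\Delta$ with $N$ top faces has density at most $\Delta^2/N$, since $|N(v)|\le n\Delta$ and each vertex has weight at most $\Delta/((n+1)N)$.
\end{observation}

\subsection{Hyper-regular and type-regular complexes}
Both notions are taken from \cite{FI}, and both refer to unweighted complexes.

\begin{definition}[Hyper-regular]
$X$ is $(d_0,\ldots,d_{n-1})$-regular if for $1\le i\le n$ the link of every face with $i$ vertices has exactly $d_{i-1}$ vertices. Such a complex is called hyper-regular.
\end{definition}

\begin{definition}[Type-regular]
An $(n+1)$-partite complex is type-regular if for all $J\subsetneq I$ and $i\notin J$, the link of every face of type $J$ has the same number $d_J(i)$ of vertices of type $i$.
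\end{definition}

In a hyper-regular complex small density passes from one level of links to the next. This is the simplest instance of the mechanism behind all our proofs.

\begin{proof}[Proof of Theorem \ref{thm:threshold}(3)]
Let $\lambda=\eta/n\le1/2$, let $d_{-1}$ be the number of vertices, and put $a_i=d_i/d_{i-1}$. Then $a_0\le1/2$. Take a face $S$ with $|S|=i\le n/2$ and a vertex $u$ of $X_S$, and let $A$ be the vertex set of $X_{S\cup\{u\}}$. All the measures $\mu_S$ are uniform, so $\mu_S(A)=a_i$ and $\Pr[y_1,y_2\in A]\ge a_ia_{i+1}$. Applying \eqref{eq:mix} to $\one_A$ gives $a_{i+1}\le a_i+\lambda(1-a_i)$. Hence, for $i\le n/2$,
\[
1-a_i\ \ge\ \tfrac12(1-\lambda)^i\ \ge\ \tfrac12e^{-\eta}=:\theta .
\]
It follows that $d_j\ge\exp(\theta(\lfloor n/2\rfloor-j))$ for $0\le j\le n/2$. Therefore $\Delta(X)=d_0\cdots d_{n-1}/n!\ge\exp(\Omega(\theta n^2))$ for large $n$.
\end{proof}

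\section{Correlation and exchange}\label{sec:tools}
All random variables take finitely many values. The \emph{maximal correlation} $\rho(Y,Z)$ is the least $\rho\ge0$ such that $\operatorname{Cov}(f(Y),g(Z))\le\rho\sqrt{\Var f(Y)\Var g(Z)}$ for all $f,g$. Equivalently, it is the least $\rho\ge0$ such that $\Var\E[f(Y)\mid Z]\le\rho^2\Var f(Y)$ for all $f$. The next lemma is the known bound for swap walks \cite{AJT,DD,GLL}, and we include its proof.

\begin{lemma}\label{lem:blocks}
Suppose that any two of the variables $Y_1,\ldots,Y_k,Z_1,\ldots,Z_l$ have maximal correlation at most $\lambda$, conditioned on any values of any subset of the others. Then $Y=(Y_1,\ldots,Y_k)$ and $Z=(Z_1,\ldots,Z_l)$ satisfy $\rho(Y,Z)\le\sqrt{kl}\,\lambda$.
\end{lemma}

\begin{proof}
Suppose that $\rho(U,V)\le a$, and that $\rho(U,W)\le b$ conditioned on each value of $V$. Then
\[
\Var\E[f(U)\mid V,W]=\Var\E[f(U)\mid V]+\E\Var\big(\E[f(U)\mid V,W]\;\big|\;V\big)\le(a^2+b^2)\Var f(U).
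\]
Adding the $Z_j$ one at a time gives $\rho(Y_i,Z)^2\le l\lambda^2$, conditioned on any values of $Y_1,\ldots,Y_{i-1}$. Adding the $Y_i$ one at a time then gives $\rho(Z,Y)^2\le kl\lambda^2$.
\end{proof}

The second lemma says that weakly correlated variables cannot carry the same information. If each of them distinguishes $\nu$ from $\mu$, then one of them still does so when the other is known.

\begin{lemma}[Exchange inequality]\label{lem:exchange}
Let $\mu$ and $\nu$ be two laws of a pair $(B,B')$, with the support of $\nu$ contained in that of $\mu$. Suppose that $\rho(B,B')\le\rho$ under $\mu$. On the support of $\nu$ define
\[
\iota(b\mid b')=\log\frac{\nu(b\mid b')}{\mu(b\mid b')},\qquad
\iota(b'\mid b)=\log\frac{\nu(b'\mid b)}{\mu(b'\mid b)} .
\]
Then for every set $\cA$ of values of $B$ and every set $\cA'$ of values of $B'$,
\[
\E_\nu\Big[\one_{\cA}(B)\,\one_{\cA'}(B')\,e^{-(\iota(B\mid B')+\iota(B'\mid B))/2}\Big]\ \le\ \sqrt{\mu(\cA)\mu(\cA')}+\rho .
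\]
\end{lemma}

\begin{proof}
Using the marginal laws, put $f(b)=\one_{\cA}(b)\sqrt{\nu(b)/\mu(b)}$ and $g(b')=\one_{\cA'}(b')\sqrt{\nu(b')/\mu(b')}$. Then $\E_\mu f^2\le1$, and $\E_\mu f\le\sqrt{\mu(\cA)}$ by Cauchy--Schwarz. The same holds for $g$, so $\E_\mu[fg]$ is at most the right hand side. For $(b,b')$ in the support of $\nu$,
\[
\nu(b,b')\,e^{-(\iota(b\mid b')+\iota(b'\mid b))/2}=\mu(b,b')\sqrt{\frac{\nu(b)\nu(b')}{\mu(b)\mu(b')}} .
\]
Since $fg\ge0$, the left hand side is at most $\E_\mu[fg]$.
\end{proof}

\section{Arbitrary complexes with strong expansion}\label{sec:small}
In this section we prove Theorem \ref{thm:small}. The dimension $n\ge200$ is fixed, and
\[
L=\log(1/\lambda),\qquad \varepsilon=2\log L .
\]
We take $L$ large in terms of $n$. We write $o(L)$ for any quantity bounded in absolute value by $C_n\log L$, where $C_n$ depends only on $n$.

Write a random top face as a tuple $(\xi_i)_{i\in I}$. In the partite case $\xi_i$ is its vertex of type $i$, and in the two-sided case the vertices are listed in random order. In both cases any two coordinates have maximal correlation at most $n\lambda$, conditioned on any values of any other coordinates. This is immediate in the two-sided case. In the partite case, consider a link with $r$ parts. Let $f,g$ be functions of mean $0$, variance $1$ and correlation $\rho$ on two of the parts. The function equal to $f$ and $g$ on these parts and to $0$ elsewhere has mean $0$ and Rayleigh quotient $\rho/(r-1)$, so $\rho\le n\lambda$.

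By Lemma \ref{lem:blocks}, for disjoint $B,B',S\subseteq I$,
\begin{equation}\label{eq:blockcorr}
\rho(\xi_B,\xi_{B'})\le n^2\lambda\quad\text{conditioned on any value of }\xi_S .
\end{equation}

\subsection{A typical face}
Let $x$ be a possible value of $\xi$. For disjoint sets of indices define
\[
p(S)=\Pr[\xi_S=x_S],\qquad \ell(B\mid S)=\log\frac{p(S)}{p(S\cup B)}\ge0,\qquad
i(a;B\mid S)=\ell(a\mid S)-\ell(a\mid S\cup B).
\]
We identify an index with the corresponding singleton. Directly from the definitions,
\[
i(a;b\mid S)=i(b;a\mid S),\qquad i(a;B\cup B'\mid S)=i(a;B\mid S)+i(a;B'\mid S\cup B).
\]

\begin{lemma}\label{lem:typical}
There is a face $x$ for which the following hold, for all choices of pairwise disjoint arguments.
\begin{itemize}
\item[(P0)] $\ell(I\setminus a\mid a)\le\log(n!\,\Delta(X))+\varepsilon$.
\item[(P1)] $i(a;B\mid S)\ge-\varepsilon$.
\item[(P2)] $i(a;b\mid\emptyset)\ge L-\varepsilon$.
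\item[(P3)] If $0\le t\le L$ is an integer, $i(a;B\mid S)\ge t$ and $i(a;B'\mid S)\ge t$, then
\[
i(a;B\mid S\cup B')+i(a;B'\mid S\cup B)\ge2(t-\varepsilon).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Draw $x$ according to the law of $\xi$. We show that each single instance fails with probability $O_n(e^{-\varepsilon})=O_n(L^{-2})$. There are $O_n(L)$ instances, so the lemma follows for large $L$.

Given $x_a$, the other coordinates have at most $n!\,\Delta(X)$ possible values. Hence (P0) fails with probability at most $e^{-\varepsilon}$.

For the other statements fix $x_S$ and $x_a$. Let $\mu$ be the law of $\xi$ given $\xi_S=x_S$, and let $\nu$ be its law given also $\xi_a=x_a$. The remaining coordinates of $x$ are distributed according to $\nu$, and
\[
i(a;B\mid S)=\log\frac{\nu(x_B)}{\mu(x_B)} .
\]
Thus (P1) fails with probability at most $e^{-\varepsilon}$. In (P2) we have $S=\emptyset$ and $x_b\in N(x_a)$, and the density assumption gives $\mu(\xi_b\in N(x_a))\le(n+1)\lambda$. So (P2) fails with probability at most $e^{L-\varepsilon}(n+1)\lambda=(n+1)e^{-\varepsilon}$.

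For (P3), let $\cA$ be the set of values of $\xi_B$ whose $\nu$-probability is at least $e^t$ times their $\mu$-probability, and define $\cA'$ in the same way for $B'$. Both sets have $\mu$-measure at most $e^{-t}$. The two terms in the conclusion of (P3) are $\iota(x_B\mid x_{B'})$ and $\iota(x_{B'}\mid x_B)$. By Lemma \ref{lem:exchange}, \eqref{eq:blockcorr} and Markov's inequality, (P3) fails with probability at most
\[
e^{t-\varepsilon}(e^{-t}+n^2\lambda)\le(1+n^2)e^{-\varepsilon}.\qedhere
\]
\end{proof}

From now on $x$ is fixed. The next lemma shows that sets which are informative about $a$ separately are also informative one after another, provided the least informative one is always revealed first.

\begin{lemma}[Ordering lemma]\label{lem:order}
Let $a,S,B_1,\ldots,B_r$ be pairwise disjoint. Suppose that $i(a;B_j\mid S)\ge s$ for all $j$, where $L/2\le s\le L$. Then the sets $B_j$ can be reordered so that
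\[
i(a;B_j\mid S\cup B_1\cup\cdots\cup B_{j-1})\ge s-o(L)\qquad\text{for all }j .
\]
In particular, $\ell(a\mid S)\ge rs-o(L)$.
\end{lemma}

\begin{proof}
Let $B_1$ be a set minimizing $i(a;B_j\mid S)$. For $j\ne1$ the chain rule gives
\[
i(a;B_j\mid S\cup B_1)-i(a;B_1\mid S\cup B_j)=i(a;B_j\mid S)-i(a;B_1\mid S)\ge0 .
\]
By (P3) with $t=\lfloor s\rfloor$, the sum of the two terms on the left is at least $2(s-1-\varepsilon)$. Therefore $i(a;B_j\mid S\cup B_1)\ge s-1-\varepsilon$ for all $j\ne1$. Repeat this with $S\cup B_1$ and $s-1-\varepsilon$ in place of $S$ and $s$. There are at most $n$ rounds, so the total loss is $o(L)$.

The $r$ terms in the statement add up to $\ell(a\mid S)-\ell(a\mid S\cup B_1\cup\cdots\cup B_r)$, which is at most $\ell(a\mid S)$.
\end{proof}

\subsection{The dichotomy}
\begin{proof}[Proof of Theorem \ref{thm:small}]
Split $I$ into a set $A$ of size $T=\lfloor n/2\rfloor$ and its complement $Z$. Put $k=\lfloor\sqrt n\rfloor$ and $M=\lfloor n/(2k)\rfloor$.

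Fix $u\in Z$. By (P2) and Lemma \ref{lem:order}, we can list $A$ as $v_1,\ldots,v_T$ so that, with $S_t=\{v_1,\ldots,v_{t-1}\}$,
\begin{equation}\label{eq:chain}
i(u;v_t\mid S_t)\ge L-o(L)\qquad(1\le t\le T).
\end{equation}
This order depends on $u$. Call a $k$-set $K\subseteq Z\setminus u$ \emph{bad for $t$} if $i(v_t;K\mid S_t)\ge L/2$. Call $t$ \emph{fragile} if at least half of the $k$-subsets of $Z\setminus u$ are bad for $t$.

\medskip\noindent\emph{Case 1: for some $u$, at least $T/2$ steps are fragile.}
Since $|Z\setminus u|\ge n/2$, we can choose $M$ disjoint $k$-subsets of $Z\setminus u$ at random. If $t$ is fragile, then on average at least $M/2$ of them are bad for $t$. So there are at least $M/2$ disjoint bad sets. Lemma \ref{lem:order}, applied to these sets with $a=v_t$, gives
\[
\ell(v_t\mid S_t)\ge ML/4-o(L).
\]
Sum this over the fragile $t\ge2$, and recall that $\ell\ge0$. By (P0),
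\begin{equation}\label{eq:case1}
\log\Delta(X)\ge\ell(A\setminus v_1\mid v_1)-o(L)\ge\Big(\frac T2-1\Big)\frac{ML}4-o(L).
\end{equation}

\medskip\noindent\emph{Case 2: for every $u$, fewer than $T/2$ steps are fragile.}
Fix $u$ and a $k$-set $K\subseteq Z\setminus u$. Expanding $i(v_t;K\cup u\mid S_t)$ by the chain rule in two ways gives
\[
i(u;v_t\mid S_t\cup K)=i(u;v_t\mid S_t)+i(v_t;K\mid S_t\cup u)-i(v_t;K\mid S_t).
\]
If $K$ is not bad for $t$, this is at least $L/2-o(L)$, by \eqref{eq:chain} and (P1). In any case it is at least $-\varepsilon$. Moreover,
\[
\ell(u\mid K)\ge\ell(u\mid K)-\ell(u\mid K\cup A)=\sum_{t=1}^Ti(u;v_t\mid S_t\cup K).
\]
Averaging over $K$, we get $\E_K\,\ell(u\mid K)\ge TL/8-o(L)$ for every $u\in Z$.

Now let $u_0,\ldots,u_k$ be random distinct elements of $Z$, and put $K_j=\{u_0,\ldots,u_k\}\setminus u_j$. By (P1), $\ell(u_j\mid\{u_0,\ldots,u_{j-1}\})\ge\ell(u_j\mid K_j)-\varepsilon$. Sum this over $1\le j\le k$ and take expectations. By (P0),
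\begin{equation}\label{eq:case2}
\log\Delta(X)\ge\E\,\ell(\{u_1,\ldots,u_k\}\mid u_0)-o(L)\ge\frac{kTL}8-o(L).
\end{equation}

The coefficient of $L$ in \eqref{eq:case1} is at least $\frac{n^{3/2}}{32}(1-\frac5n)(1-\frac2{\sqrt n})$. In \eqref{eq:case2} it is at least $(\sqrt n-1)(n-1)/16$. For $n\ge200$ both are strictly larger than $n^{3/2}/40$, and the theorem follows for large $L$.
\end{proof}

\section{Complexes beyond the trickling-down threshold}\label{sec:threshold}
When $\lambda$ is of order $1/n$ we cannot afford the union bound of Lemma \ref{lem:typical}. We work with entropy instead, and replace the second use of the ordering lemma by a concentration inequality. Throughout this section $X$ is an $\eta$-expander, $\lambda=\eta/n$, and $n$ is large in terms of $\eta$.

Let $|S|\le n/2$, and let $r=n+1-|S|$. The sum $\sum_{j\le r}f(y_j)$ has nonnegative variance, so all eigenvalues of the walk on $X_S$ are at least $-1/(r-1)\ge-2/n\ge-\lambda$. Hence $\rho(y_1,y_2)\le\lambda$ in $X_S$. By Lemma \ref{lem:blocks},
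\begin{equation}\label{eq:swap}
\rho\big((y_1,\ldots,y_k),(y_{k+1},\ldots,y_{2k})\big)\le k\lambda\quad\text{in }X_S,\qquad\text{whenever }|S|+2k\le n/2 .
\end{equation}

\subsection{Concentration}
It is a familiar principle that spectral bounds which survive external fields imply concentration \cite{AJKPV,CE}. Here the bounds survive because we restrict to few enough blocks for the Trickling-Down Theorem to apply after reweighting.

\begin{lemma}\label{lem:chernoff}
Let $|S|\le n/4$, $k\ge1$ and $M=\lfloor1/(6k\lambda)\rfloor\ge1$. Let $B_1,\ldots,B_M$ be the consecutive $k$-blocks of $(y_1,\ldots,y_{Mk})$ in $X_S$. For every function $f$ on $k$-blocks with values in $[0,1]$, and every $0<\delta\le1/2$,
\[
\Pr\Big[\frac1M\sum_{j=1}^Mf(B_j)\ge\E f(B_1)+\delta\Big]\le e^{-\delta^2M}.
\]
\end{lemma}

\begin{proof}
Let $F=\sum_jf(B_j)$ and $\psi(t)=\log\E e^{tF}$. We claim that $\psi''(t)\le M/2$ for $0\le t\le1$. This gives $\psi(t)\le t\,\E F+Mt^2/4$, and the lemma follows from Markov's inequality with $t=2\delta$.

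Recall that $\psi''(t)$ is the variance of $F$ under the law reweighted by $e^{tF}$. So the claim is clear if $M=1$. Otherwise, the random set $\{B_1,\ldots,B_M\}$ is a top face of a weighted $(M-1)$-dimensional complex $Y$, whose vertices are $k$-blocks. Since $Mk\le n/12$, the bound \eqref{eq:swap} shows that $Y$ is a one-sided $\frac1{6M}$-HDX. In particular $Y$ and its links of dimension at least $1$ are connected. Let $Y_t$ be the same complex with the weight of each top face multiplied by $\prod_jw(B_j)$ and then normalized, where $w=e^{tf}$ takes values in $[1,e]$.

Consider a $1$-dimensional link of $Y$. Let $W(b,b')$ be the law of a directed edge in it, and $\pi$ its marginal. Up to a common factor, the corresponding link of $Y_t$ has edge weights $W_t(b,b')=w(b)W(b,b')w(b')$ and vertex weights $\pi_t(b)=\sum_{b'}W_t(b,b')\ge w(b)\pi(b)$. If $\varphi$ satisfies $\sum_b\pi(b)w(b)\varphi(b)=0$, then \eqref{eq:mix} applied to $w\varphi$ gives
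\[
\sum_{b,b'}W_t(b,b')\varphi(b)\varphi(b')\le\frac1{6M}\sum_b\pi(b)w(b)^2\varphi(b)^2\le\frac e{6M}\sum_b\pi_t(b)\varphi(b)^2 .
\]
These $\varphi$ form a hyperplane. By the Courant--Fischer theorem, the link has second eigenvalue at most $e/(6M)\le1/(2M)$. By Lemma \ref{lem:trickle}, $Y_t$ is a one-sided $\frac1M$-HDX. Therefore, in $Y_t$,
\[
\Var F\le M\Big(1+\frac{M-1}M\Big)\Var f(B_1)\le\frac M2.\qedhere
\]
\end{proof}

\begin{remark}
Take $S=\emptyset$ and $k=1$. By Jensen's inequality, the bound on the moment generating function passes from the average over $M$ random vertices of a top face to the average over the whole face. Thus the top faces of an $\eta$-expander obey a Chernoff bound $\exp(-\delta^2\lfloor n/(6\eta)\rfloor)$. In \cite{DH}, under the trickling-down condition, the exponent for top faces is of order $\sqrt n$.
\end{remark}

We use the lemma in the following form: a vertex which affects the law of a block must be rare.

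\begin{lemma}\label{lem:rare}
Let $S$, $k$ and $M$ be as in Lemma \ref{lem:chernoff}, and let $v$ be a vertex of $X_S$. Suppose that some set $\cB$ of $k$-blocks has probability $\beta$ in $X_S$, and probability at least $\beta+\delta$ in $X_{S\cup\{v\}}$, where $\delta>0$. Then
\[
\mu_S(v)\le\frac2\delta\,e^{-\delta^2M/4}.
\]
\end{lemma}

\begin{proof}
In $X_S$, consider $y_1$ and the $M$ blocks that follow it. Let $F\in[0,1]$ be the fraction of these blocks that lie in $\cB$. By Lemma \ref{lem:chernoff}, $\Pr[F\ge\beta+\delta/2]\le e^{-\delta^2M/4}$. Given $y_1=v$, the mean of $F$ is at least $\beta+\delta$, so this event has conditional probability at least $\delta/2$.
\end{proof}

\subsection{Arbitrary complexes}
\begin{proof}[Proof of Theorem \ref{thm:threshold}(1)]
List a random top face in random order as $x_0,\ldots,x_n$, and let $h_k=H(x_k\mid x_0,\ldots,x_{k-1})$ be the conditional Shannon entropy. By exchangeability $h_k$ is nonincreasing. We show that
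\begin{equation}\label{eq:hk}
h_k\ge c_1\,n/k\qquad\text{for }16\le k\le\sqrt n,
\end{equation}
where $c_1>0$ depends only on $\eta$.

Let $B=(x_1,\ldots,x_k)$ and $B'=(x_{k+1},\ldots,x_{2k})$, with joint law $\mu$. Fix a vertex $u$, and let $\nu$ be their joint law given $x_0=u$. Let $\cA$ be the set of blocks contained in $N(u)$, so that $\nu(\cA)=1$. Under $\mu$, the fraction of the vertices of $B$ that lie in $N(u)$ has mean at most $1/2$. By \eqref{eq:mix}, its variance is at most $(1/k+\lambda)/4$. So $\mu(\cA)\le1/k+\lambda$ by Chebyshev's inequality. Lemma \ref{lem:exchange} and \eqref{eq:swap} now give
\[
\E_\nu\,e^{-(\iota(B\mid B')+\iota(B'\mid B))/2}\le\frac1k+\lambda+k\lambda\le\frac18 .
\]
Hence $\iota(B\mid B')+\iota(B'\mid B)\ge2\log4$ with $\nu$-probability at least $1/2$. Both $\mu$ and $\nu$ are symmetric in $B$ and $B'$, so $\nu(\iota(B\mid B')\ge\log4)\ge1/4$.

For a value $b'$ of $B'$, let $\cB=\{b:\iota(b\mid b')\ge\log4\}$ and $q(b')=\nu(\cB\mid b')$. The mean of $q(B')$ under $\nu$ is at least $1/4$, so $q(B')\ge1/8$ with $\nu$-probability at least $1/8$. Fix such a value $b'$, and let $S$ be its set of vertices. The set $\cB$ has probability $q(b')$ in $X_{S\cup\{u\}}$ and at most $q(b')/4$ in $X_S$. The difference is more than $1/12$, so Lemma \ref{lem:rare} gives
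\[
\log\frac1{\mu_S(u)}\ge\frac M{576}-\log24,\qquad M=\Big\lfloor\frac n{6\eta k}\Big\rfloor .
\]
For all other values $b'$ the left hand side is nonnegative. Averaging over $B'$ and $u$ gives $h_k=H(x_0\mid B')\ge(M/576-\log24)/8$, which proves \eqref{eq:hk}.

Put $J=\lfloor\sqrt n\rfloor$. Given $x_0$, the tuple $(x_1,\ldots,x_J)$ has at most $n^J\Delta(X)$ possible values. Therefore
\[
\log\Delta(X)+J\log n\ge\sum_{k=1}^Jh_k\ge c_1n\sum_{k=16}^J\frac1k,
\]
and $\log\Delta(X)=\Omega(n\log n)$. Finally, $H(x_1\mid x_0)\ge h_{16}\ge c_1n/16$, so some vertex has at least $e^{c_1n/16}$ neighbors.
\end{proof}

\subsection{Type-regular complexes}
Let $X$ be type-regular, and let $x_i$ be the vertex of type $i$ in a uniformly random top face. For types $i$ and sets of types $S,K$, write
\[
H(i\mid S)=H(x_i\mid x_S),\qquad \mathcal I(i;K\mid S)=H(i\mid S)-H(i\mid S\cup K)\ge0 .
\]
By type-regularity, $H(i\mid S)=\log d_S(i)$ for $i\notin S$. Type-regularity also gives $\mathcal I$ an exact meaning when $i,K,S$ are disjoint. Let $\tau$ be any face of type $S$, and $w$ any vertex of type $i$ in $X_\tau$. Then the fraction of the type $K$ faces of $X_\tau$ that also lie in $X_{\tau\cup\{w\}}$ is $e^{-\mathcal I(i;K\mid S)}$.

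Put $T=\lfloor n/(20\eta)\rfloor$ and $\kappa=\frac12\log\frac43$. The following claim takes the place of \eqref{eq:chain}.

\begin{claim}\label{cla:chain}
For every type $u$ there are distinct types $v_1,\ldots,v_T$, different from $u$, such that $\mathcal I(u;v_t\mid S_t)\ge2\kappa$ for all $t$, where $S_t=\{v_1,\ldots,v_{t-1}\}$.
\end{claim}

\begin{proof}
Write $a(l\mid S)=e^{-\mathcal I(u;l\mid S)}$. We maintain a set $S$ of chosen types, a set $R$ of available types, and the potential $\Phi=\sum_{l\in R}a(l\mid S)$. Initially $S=\emptyset$ and $R=I\setminus u$. The density assumption says that initially $\Phi\le(n+1)/2$. In each round we first discard from $R$ every type with $a(l\mid S)>3/4$. We then move one type from $R$ to $S$, as follows.

Take a face $\tau$ of type $S$ and a vertex $w$ of type $u$ in $X_\tau$. Let $A$ be the set of vertices of $X_{\tau\cup\{w\}}$ with types in $R$, and let $r=n+1-|S|$. Then $\mu_\tau(A)=\Phi/r$. Both ends of an edge of $X_{\tau\cup\{w\}}$ with types in $R$ lie in $A$. So \eqref{eq:mix}, applied to $\one_A$ in $X_\tau$, gives
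\[
\frac1{r(r-1)}\sum_{v\in R}a(v\mid S)\sum_{l\in R\setminus v}a(l\mid S\cup v)\ \le\ \frac{\Phi^2}{r^2}+\lambda\frac\Phi r .
\]
Hence some $v\in R$ satisfies $\sum_{l\in R\setminus v}a(l\mid S\cup v)\le\Phi+\lambda r\le\Phi+2\eta$. We move this $v$ to $S$. It was not discarded, so $\mathcal I(u;v\mid S)\ge2\kappa$ at the time it was chosen.

Each choice increases $\Phi$ by at most $2\eta$, and each discard decreases it by more than $3/4$. So in $T$ rounds at most $\frac43\big(\frac{n+1}2+2\eta T\big)\le0.8n+1$ types are discarded. Since $T\le n/40$, the set $R$ never becomes empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}(2)]
Let $k=\lfloor\sqrt n\rfloor$, and let $K$ be a uniformly random $k$-subset of $I$. Fix $u$ and the types given by Claim \ref{cla:chain}. Call $t$ \emph{fragile} if $\Pr[\mathcal I(v_t;K\mid S_t)>\kappa]\ge1/2$.

We first show that, for some $c_2>0$ depending only on $\eta$,
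\begin{equation}\label{eq:fragile}
H(v_t\mid S_t)\ge c_2\sqrt n\qquad\text{for every fragile }t .
\end{equation}
Write $v=v_t$ and $S=S_t$. Complete $K\setminus(S\cup v)$ at random to a $k$-subset $K'$ of $I\setminus(S\cup v)$. Then $K'$ is uniformly distributed, and $\mathcal I(v;K'\mid S)\ge\mathcal I(v;K\mid S)$ unless $v\in K$. Hence
\[
q:=\Pr[\mathcal I(v;K'\mid S)>\kappa]\ge\frac12-\frac k{n+1}\ge\frac13 .
\]
Take a face $\tau$ of type $S$ and a vertex $w$ of type $v$ in $X_\tau$. Let $\cB$ consist of the $k$-blocks of $X_{\tau\cup\{w\}}$ whose set of types $K'$ satisfies $\mathcal I(v;K'\mid S)>\kappa$. The probability of $\cB$ in $X_{\tau\cup\{w\}}$ is $q$. In $X_\tau$ each of these sets of types is less likely, and given the set of types, a block lies in $\cB$ with probability at most $e^{-\kappa}$. So the probability of $\cB$ in $X_\tau$ is at most $e^{-\kappa}q$. The difference is at least $(1-\sqrt3/2)/3>1/25$. By Lemma \ref{lem:rare},
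\[
\frac1{(n+1-|S|)\,d_S(v)}=\mu_\tau(w)\le50\,e^{-M/2500},\qquad M\ge\frac{\sqrt n}{6\eta}-1,
\]
which proves \eqref{eq:fragile}.

Note that $\log\Delta(X)\ge H(x_I\mid x_i)$ for every type $i$. If some $u$ has at least $T/2$ fragile steps, then
\[
\log\Delta(X)\ge\sum_{t=2}^TH(v_t\mid S_t)\ge(T/2-1)\,c_2\sqrt n=\Omega(n^{3/2}).
\]

Otherwise, fix any $u$. Conditioning does not increase entropy, so
\[
\mathcal I(u;v_t\mid S_t\cup K)=H(v_t\mid S_t\cup K)-H(v_t\mid S_t\cup K\cup u)\ge\mathcal I(u;v_t\mid S_t)-\mathcal I(v_t;K\mid S_t).
\]
The left hand side is always nonnegative. If $t$ is not fragile, it is at least $\kappa$ with probability at least $1/2$. Its sum over $t$ is at most $H(u\mid K)$. Hence $\E H(u\mid K)\ge\kappa T/4$. Since $H(u\mid K)=0$ when $u\in K$, the same bound holds conditioned on $u\notin K$.

Finally, let $u_0,\ldots,u_k$ be random distinct types. Then
\[
\log\Delta(X)\ge\E\sum_{j=1}^kH(u_j\mid\{u_0,\ldots,u_{j-1}\})\ge\E\sum_{j=1}^kH\big(u_j\mid\{u_0,\ldots,u_k\}\setminus u_j\big)\ge\frac{k\kappa T}4=\Omega(n^{3/2}).\qedhere
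\]
\end{proof}

\section{Further questions}\label{sec:further}
\begin{enumerate}
\item Consider infinite families of $(n+1)$-partite $\lambda$-HDX, with $n$ fixed and $\lambda\to0$. By Theorem \ref{thm:small} and the example of Ramanujan complexes, the best exponent of $1/\lambda$ in the degree lies between $n^{3/2}/40$ and $n(n+1)$. Is it $\Theta(n^2)$? We suspect that (P0)--(P3) alone do not imply this. The nearly complete graphs of Alon, Moitra and Sudakov \cite{AMS}, which are covered by few induced matchings, suggest set functions that obey these inequalities and have subquadratic total entropy. We do not know whether any complex behaves in this way.
\item Does Theorem \ref{thm:threshold}(2) hold without type-regularity? In an irregular complex the order $v_1,v_2,\ldots$ depends on the face, so the links of its initial segments need not be typical. In Section \ref{sec:small} we dealt with this by a union bound, which requires very small $\lambda$.
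\item What is the smallest degree of an infinite family of hyper-regular expanders? In particular, is it larger than the smallest degree of a type-regular family by more than a constant factor in the exponent?
\end{enumerate}

\end{document}
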